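\documentclass[reqno,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{{\rm X}}
\newcommand{\Y}{{\rm Y}}
\newcommand{\sfd}{{\sf d}}
\newcommand{\sfs}{{\sf s}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\RCD}{{\sf RCD}}
\newcommand{\ncRCD}{{\sf ncRCD}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\,{\mathrm d}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newcommand{\step}[1]{\par\smallskip\noindent\underline{#1}\ }
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

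\title{The sharp rate of volume convergence\\ under a lower Ricci curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that on $N$-dimensional manifolds with Ricci curvature bounded from below, and on $\RCD(K,N)$ spaces without boundary, the volume of a ball is a Lipschitz function for the Gromov-Hausdorff distance. No lower bound on the volume is needed. For arbitrary $\RCD(K,N)$ spaces the estimate holds up to a logarithm. We also show that collapsed spaces have locally finite $(N-1)$-dimensional measure, with a uniform bound.
\end{abstract}

\tableofcontents

\section{Introduction}
Colding \cite{Col} and Cheeger-Colding \cite{CC} discovered that a lower bound on the Ricci curvature makes the volume continuous in the Gromov-Hausdorff topology. De Philippis-Gigli \cite{DPG} extended this to the synthetic setting. They proved that $\HH^N$ is continuous on the class of closed balls of radius $R$ in $\RCD(K,N)$ spaces, and that for integer $N$ such a space has Hausdorff dimension either $N$ or at most $N-1$. From this they obtained the stability of $\ncRCD(K,N)$ spaces, i.e.\ of $\RCD(K,N)$ spaces whose reference measure is $\HH^N$.

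The structure of these spaces is now much better understood. By Bru\`e-Semola \cite{BS} and Brena-Gigli-Honda-Zhu \cite{BGHZ}, in an $\RCD(K,N)$ space $(\X,\sfd,\mm)$ either $\HH^N(\X)=0$ or $\mm$ is a multiple of $\HH^N$. We call $\X$ \emph{collapsed} in the first case and \emph{non-collapsed} in the second, where we normalize $\mm=\HH^N$. The boundary $\partial\X$ of a non-collapsed space is the closure of the top singular stratum $S_{N-1}\setminus S_{N-2}$, and Bru\`e-Naber-Semola \cite{BNS} proved that having empty boundary is a stable property. Volume convergence has also been complemented by results on intrinsic flat convergence \cite{MPo,MPe}.

These convergence results give no rate. The closest quantitative work we know is that of Bru\`e-Mondino-Semola \cite{BMS}. They estimate the volume of an almost Euclidean ball in terms of a splitting map and show, answering a question of \cite{KLP}, that without boundary the relative volume deficit of balls of radius $r$ is on average $o(r)$. We are not aware of an earlier rate for the difference of the volumes of two arbitrary spaces.

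\bigskip

Our main result gives such a rate. Throughout the paper $N\ge2$ is an integer.

\begin{theorem}[Lipschitz continuity of $\HH^N$]\label{thm:main}
For $K\in\R$ and $R>0$ there is $C=C(K,N,R)$ with the following property. Let $Z\subset\X$ and $Z'\subset\Y$ be closed balls of radius $R$ in two $\RCD(K,N)$ spaces, with the restricted distances, and let $d:=\sfd_{\rm GH}(Z,Z')>0$.
\begin{itemize}
\item[i)] If $\X$ and $\Y$ are non-collapsed and have empty boundary, then
\begin{equation}\label{eq:main}
|\HH^N(Z)-\HH^N(Z')|\le C\,d.
\end{equation}
It is enough that each of them either has empty boundary or has a double along the boundary which is $\ncRCD(K,N)$.
\item[ii)] If one of the two spaces is collapsed, \eqref{eq:main} holds whatever the other is.
\item[iii)] In every case $|\HH^N(Z)-\HH^N(Z')|\le C\,d\log(2+1/d)$.
\end{itemize}
\end{theorem}

In particular \eqref{eq:main} holds for all complete Riemannian $N$-manifolds with ${\rm Ric}\ge K$ and all their limits. The constant does not depend on a lower volume bound, and the two spaces need not be close outside the balls. The linear rate is optimal: for (i) compare two round spheres of nearby radii, and for (ii) compare the flat tori $T^{N-1}\times S^1_\eps$ and $T^{N-1}$.

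\begin{remark}
We do not know whether the logarithm in (iii) can be removed. By (i), it can if the double of every $\ncRCD(K,N)$ space is $\ncRCD(K,N)$. This is the Doubling Conjecture, see \cite{PPV}.
\end{remark}

The uniformity under collapse comes from our second result.

\begin{theorem}[Packing of collapsed balls]\label{thm:pack}
There are $\theta_0(N)>0$ and $C(N)$ such that the following holds. Let $\X$ be $\RCD(-1,N)$ and let $B_{r_i}(x_i)$ be disjoint balls with $x_i\in B_1(\bar x)$, $r_i\le1$ and $\HH^N(B_{r_i}(x_i))\le\theta_0r_i^N$. Then $\sum_ir_i^{N-1}\le C(N)$.
\end{theorem}

In a collapsed space every ball satisfies the volume assumption. Hence the bound $\dim_\HH\X\le N-1$ of \cite{CC,DPG} becomes a bound on the measure.

\begin{corollary}[Dimension gap]\label{cor:gap}
If $\X$ is a collapsed $\RCD(K,N)$ space, then for $r\le R$ every ball $B_R(x)$ is covered by $C(K,N,R)r^{1-N}$ balls of radius $r$. In particular $\HH^{N-1}(B_R(x))\le C(K,N,R)$.
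\end{corollary}

This is sharp, as $\R^{N-1}$ shows. It is not a consequence of rectifiability, because the singular set of a collapsed space can have larger dimension than the regular set \cite{PW}. Together, Theorem \ref{thm:main} and Corollary \ref{cor:gap} make both alternatives of \cite[Theorem 1.2]{DPG} quantitative.

\bigskip

Let us outline the proof of \eqref{eq:main}. Let $F$ be an $\eps$-isometry and $e(x,x'):=\sfd(Fx,Fx')-\sfd(x,x')$. Comparing the two spaces at a scale $r$ gives an error $\eps/r$, plus the volume deficit at that scale, which is at best of order $r^2$. This cannot give more than $\eps^{2/3}$. We therefore compute the term of order $\eps/r$. It is an average of $e/r$ over pairs of points at distance about $r$. Now $e$ is subadditive along geodesics, and cutting geodesics in half almost preserves the natural measure on pairs. Hence this average is almost monotone in $r$, and it is controlled by its value at $r=1$, which is $O(\eps)$. This step is a substitute for Santal\'o's formula. The remaining errors are $\eps^2/r^2$ and the deficit, and we take $r=\sqrt\eps$.

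We thus need the deficit to be $O(r^2)$ on average. We prove this outside a family of balls with small $\sum r_i^{N-1}$, and treat those balls by induction on scales, in the spirit of \cite{BMS}. The proof of the quadratic bound uses a version of the transformation theorem of Cheeger-Jiang-Naber \cite{CJN}. It also uses the relation between the Nash entropy and the Fisher information of the heat kernel in its pole, which appears in \cite{Bam,Ge,CK}.

\section{Collapsed balls}
\subsection{Tools}
All measures have full support and, as we may, we take $K<0$. Unless otherwise stated, $C,c>0$ depend only on $N$. A number is \emph{dyadic} if it equals $2^{-n}$ for an integer $n\ge0$. We put $\sfd_y:=\sfd(\cdot,y)$ and write $\#_r(E)$ for the largest cardinality of an $r$-separated subset of $E$. By doubling, replacing $r$ by a comparable number changes $\#_r(E)$ by a bounded factor. The \emph{size} of a family of balls of radii $r_i$ is $\sum r_i^{N-1}$.

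We freely use the Bishop-Gromov inequality, the compactness of the $\RCD$ class and the splitting theorem \cite{G13}. From \cite{DPG} we use non-collapsed stability, continuity of $\HH^N$, volume rigidity and the bound $\dim_\HH S_k\le k$ (Theorems 1.2, 1.3, 1.6 and 1.8 there). We also need the following facts.

\smallskip\noindent\emph{Contraction} \cite{GRS,St}. Given $x$, almost every $y$ is joined to $x$ by a unique geodesic $[0,1]\ni\lambda\mapsto z_\lambda(x,y)$ starting at $x$. If $|K|r^2\le1$, then
\begin{equation}\label{eq:mcp}
z_\lambda(x,\cdot)_*\big(\mm|_{B_r(x)}\big)\le(1+C|K|r^2)\lambda^{-N}\mm|_{B_{\lambda r}(x)}.
\end{equation}

\noindent\emph{Laplacian comparison} \cite{G15}. The measure $D_y:=N\mm-\frac12\Delta\sfd_y^2$ satisfies $D_y\ge-C|K|\sfd_y^2\mm$. Testing the corresponding upper bound for $\Delta\sfd_y$ with a cut-off gives
\begin{equation}\label{eq:lap}
|\Delta\sfd_y|(B_r(x))\le C\,\mm(B_r(x))/r\qquad\text{if }\sfd(x,y)\ge3r,\ |K|r^2\le1.
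\end{equation}

\noindent\emph{Heat flow} \cite{AGS,JLZ}. Let $K\ge-1$, and let $P_t$ be the heat flow and $p_t$ its kernel. On bounded time intervals
\begin{equation}\label{eq:gauss}
c\,e^{-\sfd^2(x,y)/3t}\le\mm(B_{\sqrt t}(x))\,p_t(x,y)\le Ce^{-\sfd^2(x,y)/5t},
\end{equation}
and the upper bound also holds with $\sqrt t|\nabla p_t|$ or $t|\partial_tp_t|$ in place of $p_t$. It follows that
\begin{equation}\label{eq:harn}
p_t(x,y)\le C(t'/t)^{N/2}e^{-\sfd^2(x,y)/30t}\,p_{t'}(x',y)\qquad\text{if }t'\ge4t,\ t'\ge\sfd^2(x,x').
\end{equation}
For Lipschitz $f$ we have $|\nabla P_tf|^2\le e^{2|K|t}P_t|\nabla f|^2$ and
\begin{equation}\label{eq:be}
2te^{-2t}|\nabla P_tf|^2\le P_t(f^2)-(P_tf)^2\le2te^{2t}P_t|\nabla f|^2.
\end{equation}

\noindent\emph{Convergence}. Let $(\X_j,x_j)\to(\X,x)$ be pmGH-converging $\RCD(-1,N)$ spaces. Then the heat kernels converge locally uniformly \cite{AHT}. Moreover:
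\begin{itemize}
\item[(A)] Suppose that $v_j(x_j)$ and $\|\Delta v_j\|_\infty$ are bounded, and that $\limsup_jP_t|\nabla v_j|^2(x_j)<\infty$ for each $t\ge1$. Then a subsequence converges to some $v$ locally uniformly and strongly in $W^{1,2}_{loc}$, and the Laplacians converge weakly \cite{AH,Ji}. Since \eqref{eq:harn} controls the tails, $P_t|\nabla v_j|^2\to P_t|\nabla v|^2$ locally uniformly for $t>0$.
\item[(B)] On an $\RCD(0,N)$ space, a harmonic map to $\R^l$ whose components have orthonormal gradients is the projection onto a Euclidean factor \cite[Lemma 1.21]{ABS}.
\item[(C)] Suppose that $\X$ is $\RCD(0,N)$, that $\sfd(y_j,x_j)\to\infty$, and that $|\Delta\sfd_{y_j}|(B_L(x_j))\to0$ for every $L$. A limit of $\sfd_{y_j}-\sfd_{y_j}(x_j)$ is then harmonic and has slope $1$ everywhere. By \cite{Ch} and (B), it is the projection onto a factor $\R$.
\end{itemize}

\subsection{Charts}
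Let $\X$ be $\RCD(K,N)$ with $K\ge-1$. A \emph{chart} is a map $u=P_\tau f$, where $\tau>0$ and $f:\X\to\R^l$, $l\le N$, is Lipschitz. This notion is invariant under scaling. By the heat kernel bounds,
\[
\|u\|:=\Lip u+\|\Delta u\|_\infty+\Lip\Delta u\le C(N,\tau)\Lip f.
\]
Let $G:=(\langle\nabla u_a,\nabla u_b\rangle)_{a,b}$ be the Gram matrix and $G_t=G_t^u:=P_tG$. For dyadic $\rho$ put
\[
E_\rho(u):=\big\{x:\ |G_t(x)-G_{t'}(x)|>\rho^{1/4}\text{ for some }t,t'\in[\rho^2/4,\rho^2]\big\}.
\]
If $\rho_0$ is dyadic and $x\notin E_\rho(u)$ for all dyadic $\rho\in[r,\rho_0]$, then
\begin{equation}\label{eq:osc}
|G_t(x)-G_{\rho_0^2}(x)|\le7\rho_0^{1/4}\qquad\forall t\in[r^2,\rho_0^2].
\end{equation}

\begin{lemma}[Oscillation of the Gram matrix]\label{le:chart}
Let $\omega:=C\Lip u\,(|K|\Lip u+\Lip\Delta u)$. Then $t\mapsto G_t+\omega tI$ is non-decreasing on $[0,\infty)$, and for $t,\rho\le1$
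\begin{equation}\label{eq:chart}
\int_{B_4(\bar x)}|G_t-G|\d\mm\le C\|u\|^2t\,\mm(B_1(\bar x)),\qquad\#_\rho\big(E_\rho(u)\cap B_4(\bar x)\big)\le C\|u\|^2\rho^{7/4-N}.
\end{equation}
\end{lemma}
\begin{proof}
Normalize $\mm(B_1(\bar x))=1$. For a unit vector $\xi$, $v:=\xi\cdot u$ and small $t$ we have $|\nabla(P_tv-v)|\le Ct\Lip\Delta u$. Hence $P_t|\nabla v|^2\ge e^{-2|K|t}|\nabla P_tv|^2\ge|\nabla v|^2-\omega t$, and the semigroup property gives the monotonicity.

Thus $M_t:=\partial_t\tr G_t+(l+1)\omega$ is a non-negative solution of the heat equation, and $|\partial_tG_t|\le M_t$. For $t\le5$, the bounds for $p_t$ and $\partial_tp_t$ give
\[
\int_{B_5(\bar x)}M_t\d\mm\le CM_{t+1}(\bar x)\le C\|u\|^2.
\]
Integrating in $t$ we get the first estimate. Next let $t\in[\rho^2/4,\rho^2]$. Writing $M_t=P_{t-\rho^2/8}M_{\rho^2/8}$ and using \eqref{eq:harn} we see that $M_t(x)\le CM_{5\rho^2}$ on $B_\rho(x)$. For $x\in E_\rho(u)\cap B_4(\bar x)$ it follows that
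\[
\int_{B_{\rho/2}(x)}M_{5\rho^2}\d\mm\ge c\rho^{-7/4}\mm(B_{\rho/2}(x))\ge c\rho^{N-7/4}.
\]
Summing over a $\rho$-separated set we get the second estimate.
\end{proof}

In particular, covering each $E_\rho(u)\cap B_4(\bar x)$, $\rho\le\rho_0$, by balls of radius $\rho$ we obtain a family of size at most $C\|u\|^2\rho_0^{3/4}$.

\subsection{Dimension gap}
Here we prove Theorem \ref{thm:pack}. Call $x\in\X$ \emph{flat} if there is a chart $u:\X\to\R^{N-1}$ with $\lim_{t\downarrow0}G_t(x)=I$. The limit exists for every chart by Lemma \ref{le:chart}. After composing with a linear map, it is enough that it be invertible.

\begin{lemma}[Covering by charts]\label{le:cover}
Let $(\X_j,x_j)\to(\X,x)$ be $\RCD(-1,N)$ spaces and assume that $\HH^{N-1}$-a.e.\ point of $\X$ is flat. For every $\eta\in(0,\frac12)$ there is $L$ such that, for large $j$, there are at most $L$ charts $u:\X_j\to\R^{N-1}$ with $\|u\|\le L$ and a family $\mathcal B$ of balls of size at most $\eta$ with the following property. To each $y\in B_1(x_j)$ we can assign one of the charts so that, for every $r\le1/L$, either $y$ lies in a ball of $\mathcal B$ of radius at least $r$, or
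\begin{equation}\label{eq:good}
|G_t(y)-I|\le\eta\qquad\forall t\in[r^2,L^{-2}].
\end{equation}
In particular $\mathcal B$ covers the non-flat points of $B_1(x_j)$.
\end{lemma}
\begin{proof}
If equi-Lipschitz maps $f$ converge locally uniformly, so do the $\nabla P_\tau f$, by \eqref{eq:be}. Also, every chart can be written with a rational $\tau$. Hence there are countably many charts $u_l=P_{\tau_l}f_l$ on $\X$ such that each flat point satisfies $|\lim_{t\downarrow0}G^{u_l}_t-I|<\eta/4$ for some $l$. Choose equi-Lipschitz maps $f_{l,j}\to f_l$ on $\X_j$ and put $u_{l,j}:=P_{\tau_l}f_{l,j}$. Let $A_l$ bound $\|u_l\|$ and all the $\|u_{l,j}\|$. Choose dyadic $\rho_l$ with $7\rho_l^{1/4}<\eta/4$ and $\sum_lA_l^2\rho_l^{3/4}\le c\eta$.

By \eqref{eq:osc}, a flat point lies in one of the open sets $O_l:=\{|G^{u_l}_{\rho_l^2}-I|<\eta/2\}$ or in some $E_\rho(u_l)$ with $\rho\le\rho_l$. So $\bar B_1(x)$ is covered by the $O_l$ and by open balls of total size at most $\eta/2$. Take a finite subcover. By (A), for large $j$ the corresponding sets and balls of $\X_j$ cover $B_1(x_j)$. For the finitely many $l$ involved, add to these balls those covering $E_\rho(u_{l,j})\cap B_1(x_j)$, $\rho\le\rho_l$. The conclusion follows from \eqref{eq:osc} for $L$ large.
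\end{proof}

\begin{proposition}\label{pr:flat}
In an $\RCD(-1,N)$ space, $\HH^{N-1}$-a.e.\ point is flat.
\end{proposition}
\begin{proof}
We use dimension reduction, as in the proof of \cite[Theorem 1.4]{DPG}. For $N=1$ we regard every point as flat. Let $N\ge2$ and suppose that the set $S$ of non-flat points has $\HH^{N-1}(S)>0$. Fix $y\in\X$. By the density theorems \cite[2.10.19]{Fed} there is $x\in S\setminus\{y\}$ with
\[
\limsup_{r\downarrow0}r^{1-N}\HH^{N-1}_\infty(S\cap B_r(x))>0,\qquad\limsup_{r\downarrow0}r^{1-N}|\Delta\sfd_y|(B_r(x))<\infty.
\]
Take a tangent space at $x$ along radii realizing the first $\limsup$. By Lemma \ref{le:cover}, its non-flat points again have positive $\HH^{N-1}$ measure. If $\mm(B_r(x))/r^N\to\infty$, then (C) applies to the rescalings of $\sfd_y$, and the tangent splits off a line. Otherwise the tangent is a metric cone \cite[Proposition 2.8]{DPG}. We then blow up once more in the same way, at a point other than the vertex, and obtain a space containing a line.

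In both cases we find a counterexample of the form $\R\times\X'$, where $\X'$ is $\RCD(0,N-1)$ or a point. Adding the coordinate of $\R$ to a chart of $\X'$ shows that $(t,x')$ is flat whenever $x'$ is flat in dimension $N-1$. By induction the remaining $x'$ form an $\HH^{N-2}$-null set. Its product with $\R$ is $\HH^{N-1}$-null, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pack}]
Call $B_r(y)$ \emph{thin} if $\HH^N(B_r(y))\le\theta_0r^N$.

\step{Step 1: charts separate thin balls.} We claim that there are $\eta,\theta_0\in(0,\frac14)$ such that for each $L$ there is $\lambda\in(0,1/L]$ with this property: if $u:\X\to\R^{N-1}$ is a chart with $\|u\|\le L$, the ball $B_r(y)$ is thin and \eqref{eq:good} holds, then
\begin{equation}\label{eq:sep}
|u(y)-u(y')|\ge\tfrac12\sfd(y,y')\qquad\text{whenever }r\le\sfd(y,y')\le\lambda.
\end{equation}
If not, take counterexamples with $\eta=\theta_0=1/j$ and $\lambda=1/(jL_j)$. Rescale the spaces and the maps $u-u(y)$ so that $\sfd(y,y')=1$. After rescaling $\|\Delta u\|_\infty$ and $\omega$ tend to $0$. By (A) we get a harmonic map $v$ on an $\RCD(0,N)$ space whose Gram matrix satisfies $G_t\ge G$ and $G_t(y)=I$ for $t\ge1$. Then $P_1(G_t-G)(y)=0$, so $G_t=G$. Hence $G$ is harmonic and non-negative, thus constant, and $G=I$. By (B) the limit is $\R^{N-1}\times\X'$ and $v$ is the projection. By Bishop-Gromov and the continuity of $\HH^N$, the limit has $\HH^N(B_1(y))=0$, so $\X'$ is a point. Then $|v(y)-v(y')|=1$, a contradiction.

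\step{Step 2: conclusion.} Let $\Sigma(\varrho)<\infty$ be the supremum of the sizes of all families as in the statement with radii at least $\varrho$. If $\Sigma$ is unbounded, take $\varrho_j\downarrow0$ and such families of size at least $\Sigma(\varrho_j)/2$, in spaces $\X_j$ which we may assume to converge. By Proposition \ref{pr:flat} we can apply Lemma \ref{le:cover}, with the $\eta$ of Step 1.

The number of balls with $r_i>\lambda$ is bounded. For $B_\rho(z)\in\mathcal B$, the balls with $x_i\in B_\rho(z)$ and $r_i\le\rho$ have size at most $\rho^{N-1}\Sigma(\varrho_j)$, by scaling. All the other balls satisfy \eqref{eq:good} with $y=x_i$ and $r=r_i$. Divide them into boundedly many groups, each having a single chart $u$ and centres at mutual distance at most $\lambda$. Within a group the balls $B_{r_i/2}(u(x_i))\subset\R^{N-1}$ are disjoint by \eqref{eq:sep}, and they lie in a ball of radius $2$. Therefore $\Sigma(\varrho_j)/2\le\eta\Sigma(\varrho_j)+C(N,L,\lambda)$, a contradiction.
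\end{proof}

We may and will assume $\theta_0\le\omega_N/2$, where $\omega_N$ is the volume of the unit ball of $\R^N$.

\section{Non-collapsed spaces}
In this section $\X$ is $\ncRCD(K,N)$.
\subsection{The volume deficit}
For $|K|r^2\le1$ put
\[
\beta(x,r):=1-\frac{\mm(B_r(x))}{\omega_Nr^N}+C_0|K|r^2.
\]
By Bishop-Gromov we can fix $C_0(N)$ so that $\beta$ is non-decreasing in $r$ and $\beta\ge|K|r^2$. The deficit $\beta$ is continuous and scale invariant.

\begin{lemma}[Harnack inequality]\label{le:harnack}
There is $\Lambda(N)\ge1$ such that $\beta(x',r)\le\Lambda\beta(x,\Lambda r)$ whenever $\sfd(x,x')\le r$ and $|K|(\Lambda r)^2\le1$.
\end{lemma}
\begin{proof}
Let $H(x,r):=(N+1)\int_0^1t^N\beta(x,tr)\d t$. Up to a function of $r$, it equals $-\frac{N+1}{\omega_Nr^{N+1}}\int(r-\sfd_x)^+\d\mm$. So, as $\ell:=\sfd(x,x')\to0$,
\[
H(x',r)-H(x,r)=\frac{N+1}{\omega_Nr^{N+1}}\int_{B_r(x)}(\sfd_{x'}-\sfd_x)\d\mm+o(\ell).
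\]
By the triangle inequality, the integrand does not decrease when $y$ is replaced by $z_\lambda(x,y)$. The masses of the two sides of \eqref{eq:mcp} differ by at most $Cr^N\beta(x,r)$. Hence the last integral is at most
\[
(1+C|K|r^2)\lambda^{-N}\int_{B_{\lambda r}(x)}(\sfd_{x'}-\sfd_x)\d\mm+C\ell r^N\beta(x,r).
\]
Let $x$ be a regular point and $\lambda:=L\ell/r$ with $L$ large. For a unit vector $\xi\in\R^N$ we have $\int_{B_L(0)}(|z-\xi|-|z|)\d z\le CL^{N-1}$. By blow-up, the first term is then at most $C\ell r^N/L+o(\ell)$. Letting $L\to\infty$, we find that the ascending slope of $H(\cdot,r)$ is at most $C\beta(\cdot,r)/r$ almost everywhere. Since $\beta$ is continuous, the Sobolev-to-Lipschitz property gives the same bound for the local Lipschitz constant at every point.

As $r\partial_rH=(N+1)(\beta-H)\ge0$, this constant is at most $C_1(H/r+\partial_rH)$ for some $C_1(N)$. So if $\gamma$ is a unit speed geodesic from $x'$ to $x$, then $t\mapsto e^{C_1t/r}H(\gamma_t,2r+C_1t)$ is non-decreasing. We conclude because $\beta(x',r)\le2H(x',2r)$ and $H\le\beta$.
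\end{proof}

\begin{definition}[Regularity radius]
Given $\delta\in(0,10^{-2})$, let $\sfs_\X(x)$ be the largest $s$ such that $\beta(\cdot,s/\delta)\le\delta$ on $B_{s/\delta}(x)$, or $0$ if there is none.
\end{definition}
The function $\sfs_\X$ is $\delta$-Lipschitz, scales like a length, and satisfies $|K|\sfs_\X^2\le\delta^3$. We shall fix $\delta=\delta(N)$ in Section \ref{se:local}.

\subsection{Quadratic decay}
\begin{proposition}\label{pr:decay}
For every dyadic $\rho_0\le2^{-20}$ the following holds if $\delta\le\delta(N,\rho_0)$. Let $\sfs_\X(\bar x)\ge1$. There are sets $E_\rho\subset B_3(\bar x)$, for dyadic $\rho\le\rho_0$, such that $\#_\rho(E_\rho)\le C(N)\rho^{7/4-N}$ and, for all $r\le1$,
\begin{align}
\int_{B_3(\bar x)\setminus\bigcup_{\rho\ge r}E_\rho}\beta(\cdot,r)\d\mm&\le C(N,\rho_0)\,r^2,\label{eq:quad}\\
\int_{B_3(\bar x)}\beta(\cdot,r)\d\mm&\le C(N,\rho_0)\,r^{3/2}.\label{eq:32}
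\end{align}
\end{proposition}
\begin{proof}
We write $B_L:=B_L(\bar x)$. We may assume $r\le\rho_0$.

\step{Step 1: a chart which degenerates slowly.} As $\delta\to0$, the space $(\X,\bar x)$ converges to $\R^N$ by volume rigidity. Choose $f:\X\to\R^N$ with $\Lip f\le C$ converging to the identity, and let $u:=P_1f$ and $E_\rho:=E_\rho(u)\cap B_3$. The bound on $\#_\rho(E_\rho)$ follows from \eqref{eq:chart}. By (A), $G_t\to I$ locally uniformly for $t>0$. So for small $\delta$ we have $|G_t-I|\le\frac14$ on $B_4$ for $t\in[\rho_0^2,1]$. We claim that, for small $\delta$,
\begin{equation}\label{eq:transf}
G_\tau\ge c(\tau/t)^{1/4}G_t\qquad\text{on }B_4,\text{ for }0<\tau\le t\le10^3.
\end{equation}
By \eqref{eq:harn} it is enough to show $G_{t/2}\ge2^{-1/4}G_t$ on $B_4$ for dyadic $t$. Suppose this fails along a sequence $\delta_j\to0$. Let $t_j$ be the largest dyadic time at which it fails, say at $y_j$ in the unit direction $\xi_j$. Then $t_j\to0$. Put $\Phi_j(t):=\xi_j\cdot G_t(y_j)\xi_j$. By maximality, $\Phi_j(t)\le C(t/t_j)^{1/4}\Phi_j(t_j)$ on $[t_j,1]$, and in particular $\Phi_j(t_j)\ge ct_j^{1/4}$. Divide the distance by $\sqrt{t_j}$ and consider $\xi_j\cdot(u-u(y_j))/\sqrt{t_j\Phi_j(t_j)}$. The Laplacians of these functions tend to $0$. By (A) they subconverge to a harmonic $v$ on $\R^N$ with $P_t|\nabla v|^2(0)\le Ct^{1/4}$ for $t\ge1$. So $v$ is linear. This contradicts $P_1|\nabla v|^2(0)=1$ and $P_{1/2}|\nabla v|^2(0)\le2^{-1/4}$.

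\step{Step 2: Fisher information.} For $\tau\le1$ put
\[
I_\tau(x):=\int\frac{|\nabla_xp_\tau(x,y)|^2}{p_\tau(x,y)}\d\mm(y),\qquad J_\tau:=Ne^{2\tau}-2\tau I_\tau.
\]
For a.e.\ $x$, the formula $Tg:=\int g(y)\nabla_xp_\tau(x,y)\d\mm(y)=\nabla P_\tau g(x)$ defines an operator from $L^2(p_\tau(x,\cdot)\mm)$ to the $N$-dimensional fibre of the tangent module. It vanishes on constants, and its squared Hilbert-Schmidt norm is $I_\tau(x)$. By \eqref{eq:be} its squared operator norm is at most $e^{2\tau}/2\tau$. Hence $J_\tau\ge0$.

The opposite bound is the Cram\'er-Rao inequality. Let $x\in B_4$ and $Q:=e^{2\tau}G_\tau(x)$, and let $G'$ be the Gram matrix of $P_\tau u$ at $x$. Then $G-C\tau I\le G'\le Q$. By \eqref{eq:be}, the components of $(2\tau Q)^{-1/2}(u-P_\tau u(x))$ have Gram matrix at most $I$ in $L^2(p_\tau(x,\cdot)\mm)$. Applying $T$ to them we get $2\tau I_\tau\ge\tr(Q^{-1}G')=N-\tr(Q^{-1}(Q-G'))$. So, if $\lambda_\tau$ denotes the least eigenvalue of $G_\tau$,
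\begin{equation}\label{eq:cr}
J_\tau\le C\lambda_\tau^{-1}\big(|G_\tau-G|+\tau\big)\qquad\text{a.e.\ on }B_4.
\end{equation}

\step{Step 3: entropy.} For $t\le1$ let $\mathcal N_t(x):=\int p_t\log p_t(x,\cdot)\d\mm+\frac N2\log(4\pi et)$. The Laplacian comparison gives $\int\sfd_x^2\,p_t(x,\cdot)\d\mm\le2Nt+Ct^2$. Hence, by Jensen's inequality,
\[
-\mathcal N_t(x)-Ct\le\log\int(4\pi t)^{-N/2}e^{-\sfd_x^2/4t}\d\mm.
\]
The last integral is the average of $\mm(B_{\ell\sqrt t}(x))/\omega_N(\ell\sqrt t)^N$ for the weight $\ell^{N+1}e^{-\ell^2/4}\d\ell$. Using the monotonicity of $\beta$ for $\ell\in[1,2]$ and Bishop's inequality elsewhere, it is at most $1-c\beta(x,\sqrt t)+Ct$. Thus $\beta(x,\sqrt t)\le C(\mathcal N_t(x)+Ct)$.

In the variable $x$ we have $(\partial_t-\Delta)(p_t\log p_t)=-|\nabla p_t|^2/p_t$. Duhamel's formula and an integration in $y$ give, almost everywhere,
\[
\mathcal N_t=P_{t-t_0}\mathcal N_{t_0}+\int_{t_0}^tP_{t-\tau}(N-2\tau I_\tau)\frac{{\rm d}\tau}{2\tau}.
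\]
As $t_0\downarrow0$ we have $\mathcal N_{t_0}\to0$ at regular points, by the convergence of heat kernels under blow-up and \eqref{eq:gauss}. Also $|\mathcal N_{t_0}|\le C(1+\sfd_{\bar x})$ by \eqref{eq:gauss} and Bishop-Gromov. So the first term disappears in the limit. Almost everywhere on $B_3$ we obtain
\begin{equation}\label{eq:duh}
\beta(\cdot,\sqrt t)\le Ct+C\int_0^tP_{t-\tau}J_\tau\frac{{\rm d}\tau}\tau,\qquad\int_0^1P_{1-\tau}J_\tau\frac{{\rm d}\tau}\tau\le C.
\end{equation}

\step{Step 4: conclusion.} Let $t:=r^2$. For $x\in B_3$ and $y\notin B_4$, \eqref{eq:gauss} gives $p_{t-\tau}(x,y)\le Ct\,p_{1-\tau}(x,y)$. By the second bound in \eqref{eq:duh}, we may therefore replace $J_\tau$ by $J_\tau1_{B_4}$ in the first.

Let $\lambda\le1$ and $A:=\{x\in B_3:\lambda_t(x)\ge\lambda\}$. For $y\in B_4$ put $\ell:=\dist(y,A)$. We use \eqref{eq:transf} at $y$ between the times $\tau$ and $4(t+\ell^2)$, and then \eqref{eq:harn} to pass to a nearby point of $A$. Together with \eqref{eq:gauss} this gives
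\[
\lambda_\tau(y)\ge c\lambda(\tau/t)^{1/4}(1+\ell^2/t)^{-N},\qquad P_{t-\tau}1_A(y)\le Ce^{-c\ell^2/t}.
\]
From \eqref{eq:duh}, \eqref{eq:cr} and \eqref{eq:chart} we deduce
\[
\int_A\beta(\cdot,r)\d\mm\le Ct+\frac C\lambda\int_0^t\Big(\frac t\tau\Big)^{1/4}\int_{B_4}\big(|G_\tau-G|+\tau\big)\d\mm\,\frac{{\rm d}\tau}\tau\le\frac{Ct}\lambda.
\]
By \eqref{eq:osc}, the choice $\lambda=\frac12$ gives \eqref{eq:quad}. By \eqref{eq:transf}, the choice $\lambda=ct^{1/4}$ gives \eqref{eq:32}.
\end{proof}

\subsection{Size of the regularity radius}
Under a lower volume bound, estimates of the following kind are found in \cite{ABS,BNS}. Theorem \ref{thm:pack} allows us to remove that assumption. In this subsection constants may depend on $\delta$.

\begin{proposition}\label{pr:radius}
Let $\X$ be $\ncRCD(-1,N)$ and $\bar x\in\X$.
\begin{itemize}
\item[i)] For $r\le1$ we have $n(r):=\#_r(\{\sfs_\X\le r\}\cap B_1(\bar x))\le Cr^{1-N}$.
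\item[ii)] If $\partial\X=\emptyset$, $x_i\in B_1(\bar x)$ and the balls $B_{\sfs_\X(x_i)/20}(x_i)$ are disjoint, then $\sum_i\sfs_\X(x_i)^{N-1}\le C$.
\end{itemize}
\end{proposition}
\begin{proof}
In the first two steps we allow $K\in[-1,0)$ and assume that $\mm(B_\rho(x))\ge\theta\rho^N$ whenever $\sfd(x,\bar x)+\rho\le2$. Constants there depend also on $\theta$.

\step{Step 1: $n(r)\le Cr^{1-N}$.} For $x\in B_1(\bar x)$ let $A_x:=B_1(x)\setminus B_c(x)$, with $c$ so small that $\mm(A_x)\ge\theta/2$. We claim that for $L$ large
\begin{equation}\label{eq:charge}
\int_{A_x}|\Delta\sfd_y|(B_{Lr}(x))\d\mm(y)\ge r^{N-1}/L\qquad\text{if }\sfs_\X(x)\le r\le L^{-2}.
\end{equation}
Otherwise take counterexamples with $L\to\infty$. The points $y\in A_x$ with $|\Delta\sfd_y|(B_{Lr}(x))\le r^{N-1}L^{-1/2}$ have measure at least $\theta/4$. Contract this set by $z_r(x,\cdot)$ and divide the distance by $r$. By \eqref{eq:mcp}, in the limit we get a compact set of positive measure in an $\ncRCD(0,N)$ space. By (C), each of its points lies on a line through the base point. All such lines lie in the maximal Euclidean factor, so the limit is $\R^N$. By volume convergence this contradicts $\sfs_\X(x)\le r$.

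Now sum \eqref{eq:charge} over an $r$-separated set. The balls $B_{Lr}(x)$ have bounded overlap, and $|\Delta\sfd_y|(B_2(\bar x)\setminus B_{c/2}(y))\le C$ by \eqref{eq:lap}. This gives the bound.

\step{Step 2: if $\partial\X=\emptyset$, then $n(r)\le Cr^{3/2-N}$.} A limit of such spaces has no boundary, by the stability theorem of \cite{BNS}. So its singular set has dimension at most $N-2$. Near a regular point of the limit, the regularity radii of the approximating spaces are bounded from below. By compactness there is therefore $\lambda>0$ such that $\{\sfs_\X\le\lambda\}\cap B_1(\bar x)$ is always covered by balls centred in $B_1(\bar x)$, with radii $\rho_l\in[\lambda,\frac12]$ and $\sum\rho_l^{N-3/2}\le1$. After rescaling, these balls satisfy the same assumptions. Let $a(r)$ be the supremum of $r^{N-3/2}n(r)$ over all such spaces. We get $a(r)\le\sup_{[2r,1]}a$ for $r\le\lambda$, so $a$ is bounded.

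\step{Step 3: the general case.} For $x\in B_1(\bar x)$ let $\varrho(x)$ be the largest $\rho\in[0,\frac15]$ with $\mm(B_\rho(x))\ge\theta_0\rho^N$. Then $\sfs_\X\le\varrho$. By Vitali's lemma there are disjoint balls $B_{\varrho_l}(z_l)$, with $\varrho_l=\varrho(z_l)$, such that each $x$ with $\varrho(x)>0$ lies in some $B_{5\varrho_l}(z_l)$ with $\varrho(x)\le2\varrho_l$. These balls are thin unless $\varrho_l=\frac15$, so $\sum\varrho_l^{N-1}\le C$ by Theorem \ref{thm:pack}. After rescaling, Steps 1 and 2 apply to $B_{5\varrho_l}(z_l)$ with $\theta=c\theta_0$.

For (i) we may assume $r\le\frac15$. If $\varrho(x)<r$ then $B_r(x)$ is thin, so these points contribute at most $Cr^{1-N}$ by Theorem \ref{thm:pack}. The other points contribute at most $C\sum_l(\varrho_l/r)^{N-1}$. For (ii), the points assigned to $B_{5\varrho_l}(z_l)$ contribute at most $C\sum_rr^{N-1}(\varrho_l/r)^{N-3/2}\le C\varrho_l^{N-1}$, where the sum is over dyadic $r\le4\varrho_l$.
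\end{proof}

\section{Lipschitz continuity of $\HH^N$}
\subsection{Set up}\label{se:setup}
Let $\X,\Y$ be $\ncRCD(K,N)$ spaces. We write $\sfd,\mm$ for the distance and the measure of both. Let $\Omega\subset\X$ and $\tilde\Omega\subset\Y$ be compact and $F:\Omega\to\tilde\Omega$ Borel. We make three scale invariant assumptions.
\begin{itemize}
\item[(H1)] $|\sfd(Fx,Fx')-\sfd(x,x')|\le\eps$ on $\Omega\times\Omega$, and $F(\Omega)$ is $\eps$-dense in $\tilde\Omega$.
\item[(H2)] $\mu:=F_*(\mm|_\Omega)\le C\mm$ on $\{\sfs_\Y\ge\eps\}$.
\item[(H3)] For $a\in\Omega$ and $\rho\le s\le\sfs_\X(a)$ we have
\[
\#_\rho\big(\{x\in\Omega\cap B_{3s}(a):\dist(x,\X\setminus\Omega)\le\rho\}\big)\le C(s/\rho)^{N-1},
\]
and the same holds for $\tilde\Omega\subset\Y$.
\end{itemize}
Put $\nu:=\mu-\mm|_{\tilde\Omega}$ and, for $x\in\Omega$,
\[
\sfs(x):=\min\{\sfs_\X(x),\sfs_\Y(Fx)\},\qquad\sigma(x):=\min\{\dist(x,\X\setminus\Omega),\dist(Fx,\Y\setminus\tilde\Omega)\}.
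\]
The formula $\sfd(x,y):=\inf_{a\in\Omega}\{\sfd(x,a)+\eps+\sfd(Fa,y)\}$ extends the two distances to $\X\sqcup\tilde\Omega$. Let $\bar F:\X\to\X\sqcup\tilde\Omega$ be $F$ on $\Omega$ and the identity elsewhere, and put
\[
e(x,x'):=\sfd(\bar Fx,\bar Fx')-\sfd(x,x').
\]
Then $e$ is symmetric, $|e|\le2\eps$, and $e=0$ if both points are outside $\Omega$. By the triangle inequality,
\begin{equation}\label{eq:sub}
e(x,x')\le e(x,z)+e(z,x')\qquad\text{if $z$ is a midpoint of }x,x'.
\end{equation}

We localize by means of pairs of functions.

\begin{definition}[Bumps]
Let $a\in\Omega$ and $0<s\le\sfs(a)$. A \emph{bump of radius $s$ at $a$} is a pair $(\phi,\tilde\phi)$ of non-negative functions on $\X$ and $\Y$, supported in $\bar B_s(a)$ and $\bar B_s(Fa)$, such that $|\phi-\tilde\phi\circ F|\le\eps/s$ on $\Omega$ and both functions satisfy
\[
\sup\phi+s\Lip\phi\le1,\qquad|\Delta\phi|(B_\rho(x))\le\rho^{N-1}/s\quad\text{for all $x$ and all }\rho\le s.
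\]
\end{definition}
Operations on pairs are done componentwise, and a tilde always denotes the second component. Fix a smooth $\zeta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Call a finite family $(a_i,s_i)$, with $a_i\in\Omega$ and $\eps\le s_i\le\sfs(a_i)$, \emph{sparse} if each ball of radius $r$ contains at most $C$ points $a_i$ with $s_i\in[r,2r]$. We order such a family by decreasing $s_i$ and put $\chi_i:=\zeta(\sfd_{a_i}/s_i)$ and $\tilde\chi_i:=\zeta(\sfd_{Fa_i}/s_i)$.

\begin{lemma}\label{le:dec}
Let $(a_i,s_i)$ be sparse. Let $(\phi,\tilde\phi)$ be either $(1,1)$ or a bump of radius $s\ge s_1$. Write
\[
\phi=\Pi+\sum_i\phi_i,\qquad\Pi:=\phi\prod_i(1-\chi_i),\qquad\phi_i:=\phi\,\chi_i\prod_{j<i}(1-\chi_j).
\]
Then $(\phi_i,\tilde\phi_i)$ is $C$ times a bump of radius $s_i$ at $a_i$. If $r$ does not exceed any of the radii, then $r\Lip\tilde\Pi\le C$ and $|\Delta\tilde\Pi|(B_r(y))\le Cr^{N-2}$ for all $y$.
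\end{lemma}
\begin{proof}
By \eqref{eq:lap}, $(\chi_j,\tilde\chi_j)$ is $C$ times a bump of radius $s_j$. Fix a ball of radius $2s_i$ in either space. By sparseness, the sum of $1/s_j$ over those $j\le i$ whose cut-off does not vanish on this ball is at most $C/s_i$. All the bounds now follow from the Leibniz rule.
\end{proof}

\subsection{First order expansion}
In this subsection and the next we fix $a\in\Omega$ with $\sfs(a)\ge1$.

A \emph{kernel} is a function $h$ on $[0,\infty)$, vanishing on $[1,\infty)$, such that $h(|z|)$ is smooth on $\R^N$. Put $h_\rho(y,y'):=\rho^{-N}h(\sfd(y,y')/\rho)$ and $h_\rho*\nu(y):=\int h_\rho(y,\cdot)\d\nu$. Integrating over level sets we get
\begin{equation}\label{eq:mass}
\Big|\int h_\rho(y,\cdot)\d\mm-\int_{\R^N}h(|z|)\d z\Big|\le C(h)\beta(y,\rho).
\end{equation}
With $\Delta_0h(t):=h''(t)+(N-1)h'(t)/t$, the chain rule gives
\begin{equation}\label{eq:rad}
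\Delta h_\rho(y,\cdot)=\rho^{-2}(\Delta_0h)_\rho(y,\cdot)\mm+R_{y,\rho},\qquad|R_{y,\rho}|\le C(h)\rho^{-N-2}1_{B_\rho(y)}|D_y|.
\end{equation}
Fix a non-increasing kernel $k$, constant on $[0,\frac12]$, with $\int_{\R^N}k(|z|)\d z=1$. An integration by parts shows $-\rho\,\partial_\rho\int k_\rho(y,\cdot)\d\mm=\int k_\rho(y,\cdot)\d D_y$. We integrate this against ${\rm d}\rho/\rho$ on $(0,2r)$. By \eqref{eq:mass} and the lower bound on $D_y$,
\begin{equation}\label{eq:def}
\int_0^r\rho^{-N-1}|D_y|(B_\rho(y))\d\rho\le C\beta(y,2r).
\end{equation}
In particular $R_{y,r}$ has total mass at most $C(h)r^{-2}\beta(y,4r)$.

The kernel $\kappa(t):=\int_t^\infty t'k(t')\d t'$ satisfies $\partial_\rho k_\rho=\rho^{-1}(\Delta_0\kappa)_\rho$. So \eqref{eq:rad} and \eqref{eq:def} give a mean value formula. If $g$ is Lipschitz and $\Delta g$ is a finite measure, then for a.e.\ $y$
\begin{equation}\label{eq:green}
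\Big|g(y)-\int k_r(y,\cdot)g\d\mm+\int_0^r\rho\int\kappa_\rho(y,\cdot)\d\Delta g\d\rho\Big|\le C\beta(y,2r)\sup_{B_r(y)}|g|.
\end{equation}

Define a symmetric measure on $\X\times\X$ and a linear functional by
\[
\pi_r:=r^{-N-1}|k'|(\sfd/r)\,\mm\otimes\mm,\qquad\EE_r(\phi):=\int\phi(x)e(x,x')\d\pi_r(x,x').
\]
Functions on $\Omega$ are extended by $0$. For $r\le1$ we have
\begin{equation}\label{eq:triv}
|\EE_r(\phi)|\le C\frac\eps r\|\phi\|_{L^1}.
\end{equation}

\begin{lemma}[First order expansion]\label{le:exp}
Let $10\eps\le r\le1/(100\Lambda)$. Let $\psi$ be a function on $\Y$ supported in $\tilde\Omega\cap\bar B_1(Fa)$, with $\sup|\psi|+r\Lip\psi\le1$ and $|\Delta\psi|(B_r(y))\le r^{N-2}$ for all $y$. Assume that $\sigma\ge100r$ on $U:=\{x\in\Omega:\dist(Fx,\supp\psi)\le10r\}$. Then
\[
\Big|\int\psi\d\nu+\EE_r(\psi\circ F)\Big|\le C\eps r|\Delta\psi|(\Y)+C\mathcal R,
\]
where
\[
\mathcal R:=\int_U\Big(\frac{\eps^2}{r^2}+\beta_\X(x,30\Lambda r)+\beta_\Y(Fx,30\Lambda r)\Big)\d\mm(x).
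\]
\end{lemma}
\begin{proof}
Let $\{y_l\}$ be a maximal $r$-separated subset of $\supp\psi$, and pick $x_l\in\Omega$ with $\sfd(Fx_l,y_l)\le\eps$. Then $B_{50r}(x_l)\subset\Omega$ and $B_{50r}(y_l)\subset\tilde\Omega$, and $|\nu|\le C\mm$ on the latter ball. Put
\[
b_l:=\sup_{B_{20r}(x_l)}\beta_\X(\cdot,10r)+\sup_{B_{20r}(y_l)}\beta_\Y(\cdot,10r)\le1.
\]
The balls $B_{r/4}(x_l)$ are disjoint, lie in $U$, and have measure at least $cr^N$. So Lemma \ref{le:harnack} gives $\sum_lr^N(\eps^2/r^2+b_l)\le C\mathcal R$.

\step{Step 1: smoothing.} For each kernel $h$ we claim
\begin{equation}\label{eq:small}
|h_\rho*\nu(y)|\le C(h)(\eps/\rho+b_l)\qquad\text{for }y\in B_{15r}(y_l),\ \rho\le r.
\end{equation}
For $\rho\le\eps$ this follows from $|\nu|\le C\mm$. For $\rho>\eps$ pick $x$ with $\sfd(Fx,y)\le\eps$. By (H1), $h_\rho*\mu(y)$ differs from $\int h_\rho(x,\cdot)\d\mm$ by at most $C\eps/\rho$, and we apply \eqref{eq:mass} in both spaces.

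Let $w:=k_r*\nu$. Suppose that the support of $g$ is covered by Borel sets $V_l\subset B_{10r}(y_l)$, some of which may be empty. We integrate \eqref{eq:green} against $\nu$ and use Fubini's theorem and \eqref{eq:small} to get
\begin{equation}\label{eq:smooth}
\Big|\int g\d\nu-\int gw\d\mm\Big|\le C\sum_l\Big((\eps r+r^2b_l)|\Delta g|(V_l)+r^Nb_l\sup_{V_l}|g|\Big).
\end{equation}
For $g=\psi$ the right-hand side is at most $C\eps r|\Delta\psi|(\Y)+C\mathcal R$. It remains to study $\int\psi w\d\mm=\int\psi w\d\mu-\int\psi w\d\nu$.

\step{Step 2: the term quadratic in $\nu$.} We have $\int\psi w\d\nu=\int W\d\nu$, where $W:=k_r*(\psi\nu)$ is supported in the union of the balls $\bar B_{2r}(y_l)$. Let $y\in\bar B_{2r}(y_l)$ and let $h$ be a kernel. The function $g:=\psi h_r(y,\cdot)$ satisfies $|g|\le Cr^{-N}$ and $|\Delta g|(\Y)\le Cr^{-2}$. So \eqref{eq:small} and \eqref{eq:smooth}, with the single set $\bar B_{3r}(y_l)$, give $|h_r*(\psi\nu)(y)|\le C(\eps/r+b_l)$. We use this for $h=k$ and $h=\Delta_0k$. By \eqref{eq:rad} and \eqref{eq:def},
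\[
\sup_{\bar B_{2r}(y_l)}|W|+r^{2-N}|\Delta W|(\bar B_{2r}(y_l))\le C(\eps/r+b_l).
\]
Now \eqref{eq:small} and \eqref{eq:smooth} for $g=W$ give $|\int W\d\nu|\le C\sum_lr^N(\eps/r+b_l)^2\le C\mathcal R$.

\step{Step 3: the linear term.} Let $Fx\in\bar B_r(y_l)$. By Taylor's formula and \eqref{eq:mass},
\begin{align*}
w(Fx)&=r^{-N}\int_\Omega k\Big(\frac{\sfd(x,x')+e(x,x')}r\Big)\d\mm(x')-\int k_r(Fx,\cdot)\d\mm\\
&=-r^{-N-1}\int|k'|\Big(\frac{\sfd(x,x')}r\Big)e(x,x')\d\mm(x')+O\Big(\frac{\eps^2}{r^2}+b_l\Big).
\end{align*}
Hence $|\int\psi w\d\mu+\EE_r(\psi\circ F)|\le C\mathcal R$.
\end{proof}

\subsection{Almost monotonicity of the linear term}
Write $z:=z_{1/2}(x,x')$ for the midpoint and put
\[
[\phi]_r:=r^{-N}\iint_{\sfd(x,x')<r}|\phi(x)+\phi(x')-2\phi(z)|\d\mm(x)\d\mm(x').
\]
We assume that $\delta$ is as in Proposition \ref{pr:decay}, and constants in the next lemma may depend on $\rho_0$.

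\begin{lemma}[Halving geodesics]\label{le:half}
Let $0\le\phi\le1$ be Borel and supported in $\bar B_1(a)$, and let $r\le1$. Then
\[
\EE_{r/2}(\phi)\ge\EE_r(\phi)-C\eps r^{1/2}-C\frac\eps r[\phi]_r.
\]
\end{lemma}
\begin{proof}
Let $\alpha$ be the image of $2\pi_r$ under $(x,x')\mapsto(x,z)$. By \eqref{eq:mcp} we have $\alpha\le(1+C|K|r^2)\pi_{r/2}$. By \eqref{eq:mass}, the densities of the first marginals of $\alpha$ and $\pi_{r/2}$ differ by at most $C\beta(x,r)/r$. Hence the first marginal of $|\pi_{r/2}-\alpha|$ has density at most $C\beta(x,r)/r$. By symmetry and \eqref{eq:32},
\[
\EE_{r/2}(\phi)=\int\phi(z)e(x,z)\d\pi_{r/2}(x,z)\ge\int\phi(z)e(x,z)\d\alpha(x,z)-C\eps r^{1/2}.
\]
By the symmetry of $\pi_r$ and \eqref{eq:sub}, the last integral equals
\[
\int\phi(z)\big(e(x,z)+e(z,x')\big)\d\pi_r(x,x')\ge\int\phi(z)e(x,x')\d\pi_r(x,x').
\]
Replacing $\phi(z)$ by $\frac12(\phi(x)+\phi(x'))$ on the right gives $\EE_r(\phi)$, with an error at most $C\eps[\phi]_r/r$.
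\end{proof}

\begin{lemma}\label{le:second}
If $(\phi,\tilde\phi)$ is a bump of radius $s\le1$ and $r\le1$, then $[\phi]_r\le Cs^N\min\{1,(r/s)^{3/2}\}$.
\end{lemma}
\begin{proof}
For every $\lambda\in[0,1]$, the image of $r^{-N}(\mm\otimes\mm)|_{\{\sfd<r\}}$ under $z_\lambda$ is at most $C\mm$. This follows from \eqref{eq:mcp} for $\lambda\ge\frac12$, and then for all $\lambda$ by symmetry. So $[\phi]_r\le C\|\phi\|_{L^1}$, which settles the case $r\ge s$.

For $r<s$ rescale so that $s=1$, and let $f:=P_t\phi$ with $t:=r^{3/2}$. Since $|\Delta\phi|(\X)\le C$, we have $\|f-\phi\|_{L^1}\le Ct$ and $\|\Delta f\|_{L^1}\le C$. Since $\Lip\phi\le1$, we have $\|\Delta f\|_\infty\le Ct^{-1/2}$. The Bochner inequality \cite{G18} then gives $\|{\rm Hess}f\|_{L^2}\le Ct^{-1/4}$. For each $x$ and a.e.\ $x'\in B_r(x)$,
\[
|f(x)+f(x')-2f(z)|\le r^2\int_0^1|{\rm Hess}f|(z_\lambda(x,x'))\d\lambda.
\]
Indeed, the geodesics from $x$ to any Borel subset of $B_r(x)$, restricted to $\lambda\in[\lambda_0,1]$, form an optimal plan with bounded densities. We apply to it the second order differentiation formula of \cite{GT} and let $\lambda_0\downarrow0$. The pairs contributing to $[\phi]_r$ lie in a ball of radius $3$. Therefore $[\phi]_r\le C(t+r^2t^{-1/4})\le Cr^{3/2}$.
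\end{proof}

\subsection{The local estimate}\label{se:local}
\begin{proposition}\label{pr:local}
There is $\delta=\delta(N)$ such that, under (H1)--(H3), every bump $(\phi,\tilde\phi)$ of radius $s$ satisfies
\[
\mathcal D(\phi):=\int_\Omega\phi\d\mm-\int_{\tilde\Omega}\tilde\phi\d\mm\le C\eps s^{N-1}.
\]
\end{proposition}
\begin{proof}
Let $\Theta(t)$ be the least non-negative constant for which the estimate holds in all configurations with $\eps/s\ge t$. Then $\Theta$ is non-increasing and $\Theta(t)\le C/t$. By scaling, it is enough to prove that for $s=1$ and $\eps\le\eps_0(N)$
\begin{equation}\label{eq:ind}
\mathcal D(\phi)\le\big(C+\tfrac12\Theta(\eps)\big)\eps.
\end{equation}
Indeed, this implies $\Theta(t)\le\max\{C/\eps_0,\,C+\frac12\Theta(t)\}$ for every $t$. Let $a$ be the centre of the bump.

\step{Step 1: removing the bad balls.} Let $E^\X_\rho$ and $E^\Y_\rho$ be given by Proposition \ref{pr:decay} at $a$ and $Fa$, and put $r_*:=30\Lambda\sqrt\eps$. For each dyadic $\rho\in[r_*,\rho_0]$ take a maximal $\rho$-separated subset of
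\[
E'_\rho:=\{x\in\Omega\cap B_2(a):\ x\in E_\rho^\X\text{ or }Fx\in E^\Y_\rho\}
\]
and give its points the radius $10\rho$. We obtain a sparse family $(a_i,s_i)_{i\ge1}$ with $\sum s_i^{N-1}\le C\rho_0^{3/4}$. Write $\phi=\phi_0+\sum_i\phi_i$ as in Lemma \ref{le:dec}, with $\phi_0:=\Pi$. Since $\eps/s_i\ge\eps$,
\[
\sum_i\mathcal D(\phi_i)\le C\rho_0^{3/4}\Theta(\eps)\eps.
\]
This $C$ depends neither on $\rho_0$ nor on $\delta$. We now fix $\rho_0$ with $C\rho_0^{3/4}\le\frac12$, and then $\delta$ as in Proposition \ref{pr:decay}. It remains to show $\mathcal D(\phi_0)\le C\eps$.

\step{Step 2: layers.} We would like to use Lemma \ref{le:exp} with $r=\sqrt\eps$, but where $\sigma$ is small we need smaller scales. Let $r_n:=2^{-n}$, and let $n_0,\dots,n_1$ be the indices with $10\eps\le r_n\le\sqrt\eps$. For these indices put
\[
\sigma_n:=100\,r_n^{3/2}\eps^{-1/2},\qquad L_n:=\{x\in\Omega\cap B_2(a):\sigma(x)\le\sigma_n\}.
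\]
Then $100r_n\le\sigma_n\le100\eps^{1/4}$ and $\sigma_{n_1}\le C\eps$. Summing geometric series, we get
\begin{equation}\label{eq:sums}
\sum_{n=n_0}^{n_1}\Big(\frac{\eps\sigma_n}{r_n^2}+\Big(\frac{r_n}{\sigma_n}\Big)^{1/2}+\frac\eps{r_n}+\frac{r_n}{\sqrt\eps}\Big)\le C.
\end{equation}
Take a maximal $\sigma_n$-separated subset of $L_n$ and give its points the radius $10\sigma_n$. By (H3) there are at most $C\sigma_n^{1-N}$ of these \emph{layer balls}. Together with the $(a_i,s_i)$ they form a sparse family. Let $\Pi_n$ be the function $\Pi$ which Lemma \ref{le:dec} associates with $\phi$ and this family. Then $0\le\Pi_n\le\phi_0$, and $\phi-\Pi_n$ is a sum of bounded multiples of bumps, one for each ball. Since $s_i\ge\sqrt\eps$, it follows that
\begin{equation}\label{eq:Pi}
\int(\phi_0-\Pi_n)\d\mm\le C\sigma_n,\qquad\int_\Omega|\Pi_n-\tilde\Pi_n\circ F|\d\mm\le C\eps,\qquad|\Delta\tilde\Pi_n|(\Y)\le\frac C{\sqrt\eps}+\frac C{\sigma_n}.
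\end{equation}
Put $\Pi_n:=0$ for $n<n_0$ and $\psi_n:=\Pi_n-\Pi_{n-1}$. From \eqref{eq:Pi} and $\tilde\Pi_{n_1}\le\tilde\phi_0$ we get
\begin{equation}\label{eq:red}
\mathcal D(\phi_0)\le C\eps+\sum_{n=n_0}^{n_1}\int\tilde\psi_n\d\nu.
\end{equation}

\step{Step 3: expansion.} The function $\tilde\psi_n$ vanishes on $B_{3\sigma_n}(Fx)$ for $x\in L_n$, and on $B_{3\rho}(Fx)$ for $x\in E'_\rho$. In particular it vanishes near the topological boundary of $\tilde\Omega$. So Lemma \ref{le:exp} applies to $c\tilde\psi_n1_{\tilde\Omega}$ with $r=r_n$, and the corresponding set $U_n\subset B_2(a)$ meets neither $L_n$ nor any $E'_\rho$.

For $n>n_0$ the support of $\tilde\psi_n$ lies in the layer balls of generations $n-1$ and $n$. Hence $\mm(U_n)\le C\sigma_n$, and $\sigma_n<\sigma\le C\sigma_n$ on $U_n$. So the sets $U_n$ have bounded overlap. By the monotonicity of $\beta$, (H2) and \eqref{eq:quad} with $r=r_*$, the terms of the errors $\mathcal R$ which contain $\beta$ add up to at most $Cr_*^2\le C\eps$. By \eqref{eq:sums} and \eqref{eq:Pi}, the other errors satisfy
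\[
\sum_{n=n_0}^{n_1}\Big(\frac{\eps^2}{r_n^2}\mm(U_n)+\eps r_n|\Delta\tilde\psi_n|(\Y)\Big)\le C\eps.
\]
By \eqref{eq:triv} and \eqref{eq:Pi}, $\EE_{r_n}(\tilde\psi_n\circ F)$ differs from $\EE_{r_n}(\psi_n1_\Omega)$ by at most $C\eps^2/r_n$. Finally $\EE_{r_n}(\psi_n1_\Omega)=\EE_{r_n}(\psi_n)$. Indeed, if $x\notin\Omega$ and $\psi_n(x)\ne0$, then $\dist(x,\Omega)>r_n$, so $e(x,\cdot)=0$ on $B_{r_n}(x)$. Thus \eqref{eq:red} becomes
\begin{equation}\label{eq:lin}
\mathcal D(\phi_0)\le C\eps-\sum_{n=0}^{n_1}\EE_{r_n}(\psi_n).
\end{equation}

\step{Step 4: summation by parts.} Let $\Psi_n:=\phi_0-\Pi_n$, so that $0\le\Psi_n\le1$. Then
\[
\sum_{n=0}^{n_1}\EE_{r_n}(\psi_n)=\EE_1(\phi_0)-\EE_{r_{n_1}}(\Psi_{n_1})+\sum_{n=0}^{n_1-1}\big(\EE_{r_{n+1}}(\Psi_n)-\EE_{r_n}(\Psi_n)\big).
\]
The first two terms are $O(\eps)$ by \eqref{eq:triv} and \eqref{eq:Pi}. By Lemma \ref{le:half}, the last sum is at least $-C\eps-C\eps\sum_n[\Psi_n]_{r_n}/r_n$. We decompose $\phi_0$ and $\Pi_n$ into bumps and use Lemma \ref{le:second}:
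\[
\frac{[\Psi_n]_{r_n}}{r_n}\le Cr_n^{1/2}+C\sum_is_i^{N-1}\min\Big\{\frac{s_i}{r_n},\Big(\frac{r_n}{s_i}\Big)^{1/2}\Big\}+C\Big(\frac{r_n}{\sigma_n}\Big)^{1/2}.
\]
The last term is present only for $n\ge n_0$. The sum over $n$ is bounded, by \eqref{eq:sums} and $\sum s_i^{N-1}\le C$. So \eqref{eq:lin} gives $\mathcal D(\phi_0)\le C\eps$, and \eqref{eq:ind} is proved.
\end{proof}

\subsection{The global estimate}
\begin{proof}[Proof of Theorem \ref{thm:main}]
After decreasing $K$ and rescaling we may assume $K=-1$ and $R\ge1$. The volumes are bounded by $C(N,R)$, so we may assume that $d$ is small.

\step{Step 1: the collapsed case.} Let $\Y$ be collapsed. By Corollary \ref{cor:gap}, $Z'$ is covered by $C(N,R)d^{1-N}$ balls of radius $d$. So $Z$ is covered by as many balls of radius $Cd$. Each has $\HH^N$ measure at most $Cd^N$, which proves (ii). From now on both spaces are non-collapsed.

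\step{Step 2: the assumptions of Section \ref{se:setup}.} Let $\Omega:=Z$, $\tilde\Omega:=Z'$ and $\eps:=25d$. There is $F_0:Z\to Z'$ with distortion at most $3d$ and $3d$-dense image. Take a maximal $10d$-separated set $\{q_l\}\subset Z$ and a Borel partition of $Z$ into sets $Q_l\subset B_{10d}(q_l)$. The sets $\tilde Q_l:=Z'\cap B_d(F_0q_l)$ are disjoint, and each contains a ball of radius $d/2$. As $\mm$ has no atoms, there is a Borel map $F$ which sends $Q_l$ into $\tilde Q_l$ and $\mm|_{Q_l}$ to a multiple of $\mm|_{\tilde Q_l}$. It satisfies (H1). It satisfies (H2) because $\mm(Q_l)\le Cd^N$, while $\mm(\tilde Q_l)\ge cd^N$ if $\tilde Q_l$ meets $\{\sfs_\Y\ge\eps\}$.

For (H3), let $\bar x$ be the centre of $Z$ and note that $s\le10^{-3}R$. If the set in (H3) is not empty, its $\rho$-neighbourhood lies in $A:=\{|\sfd_{\bar x}-R|\le2\rho\}\cap B_{4s}(a)$, and \eqref{eq:lap} gives $|\Delta\sfd_{\bar x}|(B_{5s}(a))\le Cs^{N-1}$. We test $\Delta\sfd_{\bar x}$ against a cut-off times the truncation of $\sfd_{\bar x}-R$ at $\pm2\rho$, and get $\mm(A)\le C\rho s^{N-1}$. Balls of radius $\rho/2$ centred in $B_{3s}(a)$ have measure at least $c\rho^N$, so (H3) follows. The same argument applies to $Z'$.

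\step{Step 3: covering.} Constants may now depend on $R$. Choose a maximal family of points $a_i\in Z$ such that $s_i:=\sfs(a_i)\ge10\eps$ and $\sfd(a_i,a_j)\ge(s_i+s_j)/10$ for $i\ne j$. This family is sparse. Since $|\sfs(x)-\sfs(x')|\le\delta(\sfd(x,x')+\eps)$, the balls $B_{s_i/2}(a_i)$ cover $\{\sfs\ge10\eps\}$. Apply Lemma \ref{le:dec} to the pair $(1,1)$. Then $\sum\phi_i=1$ on $\{\sfs\ge10\eps\}$ and $\sum\tilde\phi_i\le1$. By Proposition \ref{pr:local},
\[
\HH^N(Z)-\HH^N(Z')\le\mm(\{\sfs<10\eps\})+C\eps\sum_is_i^{N-1}.
\]
By Proposition \ref{pr:radius}(i) in both spaces and (H1), we have $\#_r(\{\sfs\le r\})\le Cr^{1-N}$ for $10\eps\le r\le1$. So the first term is at most $C\eps$. For the same reason, each dyadic range of radii contributes at most $C$ to $\sum s_i^{N-1}$. Exchanging the roles of the two spaces, we obtain (iii).

The balls $B_{s_i/20}(a_i)$ are disjoint, and so are the balls $B_{s_i/20}(Fa_i)$. Each $s_i$ equals $\sfs_\X(a_i)$ or $\sfs_\Y(Fa_i)$. If both boundaries are empty, Proposition \ref{pr:radius}(ii) therefore gives $\sum s_i^{N-1}\le C$. This proves \eqref{eq:main}.

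\step{Step 4: doubles.} Suppose that $\partial\X\ne\emptyset$ and that the double $\hat\X$ is $\ncRCD(-1,N)$. The points of the top singular stratum of $\X$ have density $1$ in $\hat\X$. So the top singular stratum of $\hat\X$ lies in $S_{N-2}(\X)$, and $\HH^{N-1}(\partial\hat\X)=0$. By the $\eps$-regularity theorem of \cite{BNS} a non-empty boundary has positive $\HH^{N-1}$ measure. Hence $\partial\hat\X=\emptyset$.

We regard $Z$ as a subset of $\hat\X$ and repeat Steps 2 and 3, doing the same for $\Y$ if needed. Assumption (H2) still holds, because passing to the double at most doubles the measure of a ball. In (H3) we must also count the points within $\rho$ of $\partial\X$. Points of $\partial\X$ have density at most $\frac12$ in $\X$, so $\sfs_\X=0$ there. The required bound is thus Proposition \ref{pr:radius}(i) for $\X$ rescaled by $1/(4s)$. This completes the proof of (i).
\end{proof}

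\end{document}
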